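\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\mf}{\mathcal F}
\newcommand{\mh}{\mathcal H}
\newcommand{\mk}{\mathcal K}
\newcommand{\mr}{\mathcal R}
\newcommand{\mv}{\mathcal V}
\newcommand{\mw}{\mathcal W}
\newcommand{\ma}{\mathcal A}
\newcommand{\mb}{\mathcal B}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\title[From charged rigid spheres to the EPNS system]{Charged rigid spheres in a Navier--Stokes fluid: derivation of the Euler--Poisson--Navier--Stokes system}
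\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mean-field limit, fluid--rigid body interaction, Coulomb interaction, Brinkman force, Euler--Poisson system, modulated energy.}

\begin{document}

\begin{abstract}
We consider $N$ charged rigid spheres of radius $(6\pi N)^{-1}$ that translate and rotate freely in a three-dimensional Navier--Stokes fluid, with the no-slip condition and unregularized Coulomb repulsion. For well-prepared data, we prove that every weak solution of this system converges, as $N\to\infty$, to the solution of the pressureless Euler--Poisson--Navier--Stokes system, as long as the latter is regular. The drag force is derived, not assumed. No separation between the particles is required, and collisions are allowed. Independently distributed initial positions are covered, with the rate $N^{-1/3+\delta}$ for every $\delta>0$; the exponent $1/3$ is optimal. Near equilibrium, the convergence is uniform on the whole half-line $t\geq0$. The proof uses a modulated energy whose test function is built from a convex minimization problem that collapses clusters of particles to points.
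\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a cloud of small charged solid particles in a viscous incompressible fluid. Continuum models of such a cloud postulate a drag force between the two phases. Our purpose is to derive one of these models from Newton's laws and the Navier--Stokes equations.

Let $\T^3=\R^3/\mathbb Z^3$, and let $K$ be the mean-zero solution of $-\Delta K=\delta_0-1$. The particles are homogeneous balls $B_i=B(X_i,r)$, $1\le i\le N$, of mass $m$, with
\[
r=\frac1{6\pi N},\qquad m=\frac1N+\frac{4\pi}3r^3 .
\]
Each carries the charge $1/N$, uniformly distributed, and there is a neutralizing background. By Newton's theorem, the electric force on $B_i$ is exactly $E_i/N$, where
\[
E_i:=-\frac1N\sum_{j\neq i}\nabla K(X_i-X_j).
\]
The fluid has unit density and viscosity. Its velocity $v^N$, and the velocities $V_i$ and angular velocities $\omega_i$ of the particles, satisfy
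\begin{equation}\label{micro}
\begin{aligned}
&\pa_tv^N+(v^N\cdot\nabla)v^N+\nabla p^N-\Delta v^N=0,\quad \nabla\cdot v^N=0\quad\mbox{in }\T^3\setminus\textstyle\bigcup_i\overline{B_i},\\
&v^N=V_i+\omega_i\times(x-X_i)\quad\mbox{in }\overline{B_i},\qquad \dot X_i=V_i,\\
&m\dot V_i=\int_{\pa B_i}\Sigma\nu\,dS+\frac{E_i}N,\qquad \frac25mr^2\dot\omega_i=\int_{\pa B_i}(x-X_i)\times\Sigma\nu\,dS .
\end{aligned}
\end{equation}
Here $\Sigma=2Dv^N-p^N\mathbb I$, $D$ is the symmetric gradient, and $\nu$ is the outer normal to $B_i$.

According to Stokes' law, an isolated sphere in an ambient flow $v$ feels the force $6\pi r(v-V_i)=(v-V_i)/N$. In our scaling, the inertia of the particles, the inertia of the fluid, the drag and the electric force are therefore all of the same order. Formally, the empirical measure $f^N:=\frac1N\sum_i\delta_{(X_i,V_i)}$ and $v^N$ approach a solution of the Vlasov--Poisson--Navier--Stokes system \cite{AKS}. When the limit is monokinetic, $f=\rho\otimes\delta_u$, that system reduces to the pressureless Euler--Poisson--Navier--Stokes (EPNS) system
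\begin{equation}\label{macro}
\begin{aligned}
&\pa_t\rho+\nabla\cdot(\rho u)=0,\\
&\pa_tu+(u\cdot\nabla)u=-(u-v)+E,\qquad E=-\nabla K\star\rho,\\
&\pa_tv+(v\cdot\nabla)v+\nabla p-\Delta v=\rho(u-v),\qquad\nabla\cdot v=0 .
\end{aligned}
\end{equation}
Choi and Jung \cite{CJ} obtained \eqref{macro} as a hydrodynamic limit of a kinetic-fluid model and constructed its global solutions near equilibrium. Their kinetic model already contains the drag force, as well as a strong local alignment force. We prove that \eqref{macro} follows directly from \eqref{micro}, which contains neither.

The passage from resolved particles to drag-coupled models goes back to Brinkman \cite{Br}. For particles with prescribed positions and velocities, the drag term is justified in \cite{Al,DGR,GH,Hi}. For moving particles, Vlasov--Navier--Stokes systems have been obtained from particle models in which a regularized drag is prescribed \cite{FLR,GOPR}, and from Boltzmann mixtures \cite{BDGR}. For rigid bodies in a Navier--Stokes fluid, the results of \cite{FRZ,BFRZ2} identify regimes in which the bodies have no effect on the limit, and \cite{BFRZ1} obtains Brinkman friction from very heavy bodies. For inertial spheres in a stationary Stokes flow, H\"ofer and Schubert \cite{HS} derived the Vlasov--Stokes system in a perturbative regime of small inertia.

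The closest work is that of H\"ofer, Mecherbet and Schubert \cite{HMS}. They derive the monokinetic Vlasov--Stokes system for neutral, non-rotating spheres with the same scaling of the radius. Their proof propagates a lower bound on the distances between particles. It requires an initial separation of at least order $N^{-1/2}$, which independent positions do not have. It also works only for a short time, and they leave open the convergence on the whole lifespan of the limit solution. For charged particles we remove both restrictions, and we treat the full Navier--Stokes equations.

We use the standard weak formulation of \eqref{micro}, which remains meaningful after collisions \cite{Fe,SST}. Let $\mathsf H$ and $\mathsf V$ be the spaces of divergence-free fields in $L^2(\T^3)$ and $H^1(\T^3)$, and set $\rho^N:=\frac3{4\pi r^3N}\sum_i\mathbf 1_{B_i}$, so that the total mass density is $1+\rho^N$. Initial data consist of disjoint open balls $B_i(0)$ and a field $v^N(0)\in\mathsf H$ that is rigid on each of them.

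\begin{definition}\label{Dweak}
A weak solution of \eqref{micro} on $[0,T)$, $T\in(0,\infty]$, is a pair $(X,v^N)$ with the following properties on every compact subinterval.
\begin{enumerate}
\item[(i)] The $X_i$ are Lipschitz, take the initial values, and satisfy $|X_i-X_j|\ge2r$ for $i\ne j$.
\item[(ii)] $v^N\in L^\infty_t\mathsf H\cap L^2_t\mathsf V$, and $v^N=V_i+\omega_i\times(x-X_i)$ on $B_i$, with $V_i=\dot X_i$.
\item[(iii)] For every smooth divergence-free $\varphi$ with $D\varphi=0$ near $\{(t,x):x\in\bigcup_i\overline{B_i(t)}\}$, and a.e. $t$,
\[
\Big[\int(1+\rho^N)v^N\cdot\varphi\,dx\Big]_0^t=\int_0^t\!\!\int\big((1+\rho^N)v^N\cdot\pa_t\varphi+(v^N\otimes v^N-\nabla v^N):\nabla\varphi\big)dxds+\int_0^t\frac1N\sum_iE_i\cdot\varphi(X_i)\,ds .
\]
\item[(iv)] For a.e. $t$,
\[
\Big[\frac12\int(1+\rho^N)|v^N|^2dx\Big]_0^t+\int_0^t\|\nabla v^N\|_2^2\,ds\le\int_0^t\frac1N\sum_iE_i\cdot V_i\,ds .
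\]
\end{enumerate}
\end{definition}

Such solutions exist on $[0,\infty)$ for all initial data, as shown in Appendix \ref{app}.

\begin{definition}\label{Dreg}
A regular solution of \eqref{macro} on $[0,T)$ is a solution with $\rho\in C^1$ and $u,v\in C^2$ on $[0,T)\times\T^3$, $\rho\ge0$ and $\int\rho\,dx=1$, for which
\[
\kappa(t):=\|u-v\|_\infty+\|(\rho-1,\nabla u,\nabla v,\pa_tu,\pa_tv)\|_{C^1(\T^3)}
\]
satisfies
\[
M:=\sup_{0\le t<T}\big(\|u\|_\infty+\|v\|_\infty+\kappa\big)<\infty,\qquad L:=\int_0^T\kappa\,dt<\infty .
\]
\end{definition}

Every smooth solution on a compact time interval is regular, whatever its size. With $\mu^N:=\frac1N\sum_i\delta_{X_i}$, define
\begin{align*}
\mw_N&:=\frac12\iint_{x\ne y}K(x-y)\,d(\mu^N-\rho)(x)\,d(\mu^N-\rho)(y),\\
\mh_N&:=\|v^N-v\|_2^2+\frac1N\sum_i\big(|V_i-u(X_i)|^2+r^2|\omega_i|^2\big)+|\mw_N| .
\end{align*}
Our only assumption on the particle data is the following.
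\begin{itemize}
\item[{\bf(H)}] $\mh_N(0)\le N^{-\alpha}$ for some $\alpha>3/5$.
\end{itemize}

\begin{theorem}\label{T1}
Let $(\rho,u,v)$ be a regular solution of \eqref{macro} on $[0,T)$, and let $\alpha>3/5$. There are $C$ and $N_0$, depending only on $M$, $L$ and $\alpha$, such that for $N\ge N_0$ every weak solution of \eqref{micro} on $[0,T)$ satisfying {\bf(H)} obeys
\begin{equation}\label{main}
\mh_N(t)+W_1^2\big(f^N(t),\rho(t)\otimes\delta_{u(t)}\big)\le e^{C\sqrt{\log N}}\big(\mh_N(0)+N^{-2/3}\big)\qquad\mbox{for a.e. }t\in(0,T),
\end{equation}
where $W_1$ is the Wasserstein distance on $\T^3\times\R^3$. Moreover, along any sequence of such solutions and for every $t<T$,
\begin{equation}\label{diss}
\lim_{N\to\infty}\int_0^t\!\!\int|\nabla v^N|^2\,dxds=\int_0^t\!\!\int\big(|\nabla v|^2+\rho|u-v|^2\big)dxds .
\end{equation}
\end{theorem}

Identity \eqref{diss} shows that the frictional dissipation of \eqref{macro} is the viscous dissipation concentrated around the particles. The next result shows that {\bf(H)} holds for typical configurations.

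\begin{corollary}\label{C1}
Let $(\rho,u,v)$ be a regular solution on $[0,T)$, and let $0<\delta<1/15$. Let the $X_i(0)$ be independent with law $\rho(0)$. If their mutual distances exceed $8r$, set $V_i(0)=u(0,X_i(0))$ and $\omega_i(0)=0$, and choose a compatible $v^N(0)$ with $\|v^N(0)-v(0)\|_2\le N^{-1/3}$. Then, with probability at least $1-CN^{-\delta}$, such data exist and every weak solution starting from them satisfies
\[
\operatorname*{ess\,sup}_{0<t<T}\Big(W_1(f^N,\rho\otimes\delta_u)+\|v^N-v\|_2\Big)\le N^{-1/3+\delta}.
\]
\end{corollary}

Our second result is that the approximation does not deteriorate with time near equilibrium.

\begin{theorem}\label{T2}
Suppose that $\int\rho_0\,dx=1$, $\nabla\cdot v_0=0$, and that $\|\rho_0-1\|_{H^5}+\|u_0\|_{H^6}+\|v_0\|_{H^6}$ is sufficiently small. Then the corresponding solution of \eqref{macro} is regular on $[0,\infty)$. Consequently, Theorem \ref{T1} and Corollary \ref{C1} hold with $T=\infty$.
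\end{theorem}

\begin{remark}
Since $\rho$ is bounded, $W_1(\mu^N,\rho)\ge cN^{-1/3}$ for every configuration. The exponent $1/3$ in Corollary \ref{C1} is thus optimal.
\end{remark}

\begin{remark}
Assumption {\bf(H)} allows the spheres to touch, even at $t=0$. The threshold $3/5$ comes from the proof, and we do not claim that it is necessary. The charge is essential to our argument, so Theorem \ref{T1} does not contain the neutral result of \cite{HMS}. We do not treat limits that are not monokinetic.
\end{remark}

The proof starts from two known ideas. The first is Serfaty's modulated Coulomb energy, applied to monokinetic particle systems by Duerinckx and Serfaty \cite{Se}; see also \cite{CC}. The second is the observation of \cite{CJ} that the Coulomb energy and the viscosity together control the drag term. At the particle level, the Coulomb energy gives more: since $r\sim1/N$, it bounds the fraction of spheres that have a neighbor within distance $O(r)$. Those spheres violate Stokes' law, but the resulting error can be absorbed by Gr\"onwall's lemma.

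To use this, we need a divergence-free test function that is constant near every sphere, although the spheres may form clusters of arbitrary shape that merge and split. There are two difficulties. First, touching spheres must be given the same test velocity, and this velocity must vary slowly when clusters merge. We take $u(Y_i)$ instead of $u(X_i)$, where $Y$ minimizes a localized version of the sum-of-norms functional used in convex clustering \cite{HJBV}. The map $X\mapsto Y$ merges close points and is Lipschitz in $\ell^2$, uniformly in $N$. Second, we must bound the viscous cost of imposing a velocity on a cluster. As explained in \cite{GH}, the incompressibility constraint obstructs the usual subadditivity argument for capacities. We pull back a constant field by a map that collapses the clusters, obtained from the same minimization problem. This loses a factor $\sqrt{\log N}$, which is the source of the factor $N^{o(1)}$ in \eqref{main}.

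We write $\|\cdot\|_p$ for the norm of $L^p(\T^3)$ and $X_{ij}:=X_i-X_j$. Points of $\T^3$ that are close to each other are identified with nearby points of $\R^3$. The notation $a\ls b$ means $a\le Cb$, where $C$ depends only on $M$; in particular $\kappa^2\ls\kappa$. We always take $N$ large, and we set
\[
g:=u-v,\qquad \ell:=N^{-1/3},\qquad R:=N^{-3/5},\qquad\Lambda:=\sqrt{\log N}.
\]

Section \ref{sec:coul} collects the estimates for the Coulomb energy, and Section \ref{sec:coll} develops the collapsing maps. Theorem \ref{T1} is proved in Section \ref{sec:mf}. Corollary \ref{C1} and Theorem \ref{T2} are proved in Section \ref{sec:glob}. Appendix \ref{app} contains the construction of weak solutions.

\section{Modulated Coulomb energy}\label{sec:coul}

The two lemmas of this section are versions of estimates in \cite{Se}. We include proofs in the form that we need. Set
\[
d_i:=\min_{j\ne i}|X_{ij}|,\qquad s_i:=\tfrac14\min\{d_i,\ell\},\qquad B_i^*:=B(X_i,s_i).
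\]
The balls $B_i^*$ are disjoint. Let $\delta^\sigma$ be the uniform probability density on $B(0,\sigma)$, and define
\[
\mu^*:=\frac1N\sum_i\delta^{s_i}(\cdot-X_i),\qquad e^*:=-\nabla K\star(\mu^*-\rho).
\]

\begin{lemma}\label{Lcoer}
There is $C_0=C_0(M)$ such that, for any distinct points $X_i$, the quantity $\mf:=\mw_N+C_0\ell^2$ satisfies $\mf\ge\ell^2$ and
\begin{equation}\label{coer}
\frac1{N^2}\sum_{\substack{i\ne j\\|X_{ij}|\le\ell}}\frac1{|X_{ij}|}+\frac1{N^2}\sum_i\frac1{s_i}+\|e^*\|_2^2\ls\mf .
\end{equation}
In particular,
\begin{equation}\label{dual}
\Big|\int h\,(\mu^*-\rho)\,dx\Big|\ls\mf^{1/2}\|\nabla h\|_2\qquad\mbox{for }h\in H^1(\T^3).
\end{equation}
\end{lemma}

\begin{proof}
Let $k=(4\pi|x|)^{-1}$ and $k_{\sigma,\sigma'}=k-k\star\delta^\sigma\star\delta^{\sigma'}$. By Newton's theorem, $k_{\sigma,\sigma'}$ is nonnegative and vanishes for $|x|\ge\sigma+\sigma'$. Comparing Laplacians and mean values, we find, for small $\sigma,\sigma'$,
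\begin{equation}\label{newton}
K\star\delta^\sigma\star\delta^{\sigma'}=K-k_{\sigma,\sigma'}+\tfrac1{10}(\sigma^2+\sigma'^2).
\end{equation}
We also use the mean value estimate
\begin{equation}\label{mean}
\|\delta^\sigma\star h-h\|_\infty\ls\sigma^2\|\Delta h\|_\infty .
\end{equation}
For radii $\sigma_i\le3\ell$, let $\mu^\sigma=\frac1N\sum_i\delta^{\sigma_i}(\cdot-X_i)$. Expanding the square, and using \eqref{newton} and \eqref{mean} with $h=K\star\rho$, we obtain
\[
\|\nabla K\star(\mu^\sigma-\rho)\|_2^2+\frac1{N^2}\sum_{i\ne j}k_{\sigma_i,\sigma_j}(X_{ij})=2\mw_N+O\Big(\ell^2+\frac1{N^2}\sum_i\frac1{\sigma_i}\Big).
\]
First take $\sigma_i=3\ell$. The error is then $O(\ell^2)$, and $k_{3\ell,3\ell}(x)\ge(8\pi|x|)^{-1}$ for $|x|\le\ell$. This gives the lower bound on $\mw_N$ and the bound on the first sum in \eqref{coer}. The second sum is at most four times the first plus $4\ell^2$. Taking $\sigma_i=s_i$ now bounds $\|e^*\|_2^2$.
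\end{proof}

Let $e_i:=E_i-E(X_i)$ be the error in the electric field at the $i$-th particle.

\begin{lemma}\label{Lcomm}
Let $(X,v^N)$ be a weak solution. Suppose that vectors $U_i$ satisfy $|U_i-u(X_i)|\ls\kappa\ell$ and $|U_i-U_j|\ls\kappa|X_{ij}|$. Then, for a.e. $t$,
\[
\Big|\frac{d\mf}{dt}+\frac1N\sum_ie_i\cdot(V_i-U_i)\Big|\ls\kappa\mf .
\]
\end{lemma}

\begin{proof}
The function $\mf$ is locally Lipschitz in time because $|X_{ij}|\ge2r$. Differentiation and \eqref{mean} give
\[
\frac{d\mf}{dt}=-\frac1N\sum_ie_i\cdot V_i+\int K\star\nabla\cdot(\rho u)\,d(\mu^N-\rho)=-\frac1N\sum_ie_i\cdot V_i+\int\rho u\cdot e^*dx+O(\kappa\ell^2).
\]
By \eqref{newton} and \eqref{mean}, the average of $e^*$ over $B_i^*$ is $e_i+O(\kappa\ell^2)$; the self-interaction vanishes by symmetry.

Consider the function on $\bigcup_iB_i^*$ that equals $U_i-u$ on $B_i^*$. It is bounded by $C\kappa\ell$. It is also $C\kappa$-Lipschitz, since $|x-y|\ge|X_{ij}|/2$ for $x\in B_i^*$ and $y\in B_j^*$. Extending it with the same bounds, we obtain a field $b$ on $\T^3$ with $b=U_i$ on $B_i^*$, $\|\nabla b\|_\infty\ls\kappa$ and $\|b-u\|_\infty\ls\kappa\ell$. Up to $O(\kappa\ell^2)$, the quantity to be estimated is
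\[
-\int\mu^*b\cdot e^*dx+\int\rho u\cdot e^*dx=\int\Big(e^*\otimes e^*-\frac12|e^*|^2\mathbb I\Big):\nabla b\,dx+\int\rho(u-b)\cdot e^*dx,
\]
where we used $\nabla\cdot e^*=\mu^*-\rho$ and $\curl e^*=0$. The conclusion follows from \eqref{coer}.
\end{proof}

\section{Collapsing maps}\label{sec:coll}

The constants in this section are universal. Fix a smooth radial function $q$ on $\R^3$ with $q(y)=|y|$ for $|y|\ge1/2$. For $\lambda>0$ and $0<\varrho<1/100$, set
\[
a(y):=\lambda|y|-\lambda\varrho\,q(y/\varrho).
\]
This function is supported in $\{|y|\le\varrho/2\}$ and is $C\lambda$-Lipschitz, and $a+C\lambda|y|^2/\varrho$ is convex. Its subdifferential is $\pa a(y)=\{\nabla a(y)\}$ for $y\ne0$, and $\pa a(0)=\overline{B(0,\lambda)}$. We periodize $a$ without changing notation.

A family $Z_1,\dots,Z_n\in\T^3$, possibly with repetitions, is called \emph{$(\lambda,\varrho)$-sparse} if every ball of radius $4\varrho$ contains at most $c_0\varrho/\lambda$ of its members. Here $c_0$ is a small universal constant, fixed in the next two proofs. We write $n_k:=\#\{j\ne k:|Z_{jk}|\le3\varrho\}$.

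\subsection{Merging close points}

\begin{lemma}\label{Lprox}
To every $(\lambda,\varrho)$-sparse family one can associate points $Y_k$, with $|Y_k-Z_k|\le C\lambda n_k\le\varrho/2$, such that the following holds for $H(y):=\sum_ka(y-Y_k)$.
\begin{enumerate}
\item[(i)] The multivalued map $y\mapsto y+\pa H(y)$ has a $2$-Lipschitz inverse $\Psi:\R^3\to\R^3$. The displacement $x-\Psi(x)$ is periodic, and
\[
|x-\Psi(x)|\le C\lambda\,\#\{k:|x-Z_k|\le2\varrho\}\le\varrho/2 .
\]
\item[(ii)] $\Psi=Y_k$ on $\overline{B(Z_k,\lambda)}$. In particular, $|Y_{jk}|\le2|Z_{jk}|$, and $Y_j=Y_k$ whenever $|Z_{jk}|\le2\lambda$.
\item[(iii)] If $Z(t)$ is Lipschitz and sparse for all $t$, then $Y(t)$ is Lipschitz. For a.e. $t$ and every Lipschitz field $u$,
\[
\sum_k|\dot Y_k-u(Y_k)|^2\ls\sum_k|\dot Z_k-u(Y_k)|^2+\|\nabla u\|_\infty^2\sum_k\lambda^2n_k^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ minimize
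\[
\frac12\sum_k|Y_k-Z_k|^2+\sum_{j<k}a(Y_j-Y_k)\qquad\mbox{on }\mathcal Q:=\prod_k\overline{B(Z_k,\varrho)}.
\]
Only pairs with $|Z_{jk}|\le3\varrho$ contribute. Summing over these pairs,
\[
\frac\lambda\varrho\sum|h_j-h_k|^2\le\frac{2\lambda}\varrho\max_kn_k\sum_k|h_k|^2\le2c_0\sum_k|h_k|^2\qquad\mbox{for all }h\in(\R^3)^n .
\]
For small $c_0$ the functional is therefore $\frac12$-strongly convex on $\mathcal Q$, and the minimizer is unique. Comparing with the configuration in which $Y_k$ is replaced by $Z_k$ gives $|Y_k-Z_k|\le C\lambda n_k\le\varrho/2$. The minimizer is thus interior, and
\begin{equation}\label{EL}
Z_k=Y_k+\sum_{j\ne k}\xi_{kj},\qquad\xi_{kj}=-\xi_{jk}\in\pa a(Y_k-Y_j).
\end{equation}
By strong convexity, if $Y',Y''\in\mathcal Q$ satisfy relations of the form \eqref{EL} with left-hand sides $Z',Z''$, then
\begin{equation}\label{mono}
|Y'-Y''|_{\ell^2}\le2|Z'-Z''|_{\ell^2}.
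\end{equation}

Every ball of radius $3\varrho$ contains at most $c_0\varrho/\lambda$ of the $Y_k$. Hence $|y|^2/2+H$ is $\frac12$-strongly convex on $\R^3$, and its subdifferential has a $2$-Lipschitz inverse. The elements of $\pa H(y)$ are bounded by $C\lambda\#\{k:|y-Y_k|\le\varrho/2\}\le\varrho/2$, which completes the proof of (i). By \eqref{EL}, the set $Y_k+\pa H(Y_k)$ contains $Z_k+\pa a(0)=\overline{B(Z_k,\lambda)}$. This proves (ii).

For (iii), fix $t$. For small $h>0$, the point $Y(t+h)$ belongs to the set $\mathcal Q$ associated with $Z(t)$. Thus \eqref{mono} shows that $Y$ is Lipschitz. Set $Y'_k=Y_k+hu(Y_k)$. If $Y_k=Y_j$, then $Y_k'=Y_j'$, and we keep $\xi'_{kj}=\xi_{kj}$. Otherwise we take $\xi'_{kj}=\nabla a(Y'_{kj})$. Since $|Y'_{kj}-Y_{kj}|\le h\|\nabla u\|_\infty|Y_{kj}|$ and $|\nabla^2a(y)|\ls\lambda/|y|$, we have $|\xi'_{kj}-\xi_{kj}|\ls h\lambda\|\nabla u\|_\infty$. So $Y'$ satisfies \eqref{EL} with
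\[
Z'_k=Z_k+hu(Y_k)+O(h\|\nabla u\|_\infty\lambda n_k).
\]
Apply \eqref{mono} to $Y(t+h)$ and $Y'$, divide by $h$, and let $h\to0$.
\end{proof}

\subsection{Divergence-free fields around clusters}

The set $\mathcal C:=\Psi^{-1}(\{Y_1,\dots,Y_n\})\subset\T^3$ is a finite union of closed balls, on each of which $\Psi$ is constant. On $\T^3\setminus\mathcal C$, the map $\Psi$ is a smooth diffeomorphism onto $\T^3\setminus\{Y_k\}$. Define $\Pi:=\cof\nabla\Psi$ outside $\mathcal C$ and $\Pi:=0$ on $\mathcal C$. The matrix $\nabla\Psi$ jumps across $\pa\mathcal C$, but its cofactor matrix does not.

\begin{lemma}\label{Lcof}
The matrix field $\Pi$ is continuous and belongs to $H^1(\T^3)$. It satisfies
\[
|\Pi|\ls1,\qquad|\Pi|^2\ls\det\nabla\Psi\quad\mbox{outside }\mathcal C,\qquad\|\nabla\Pi\|_2^2\ls n\lambda\log(\varrho/\lambda).
\]
\end{lemma}

\begin{proof}
Let $x\notin\mathcal C$, $y=\Psi(x)$, $y_k=y-Y_k$ and $\hat y_k=y_k/|y_k|$. All sums below run over $I(y)=\{k:|y_k|<\varrho\}$. Set
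\[
G_k=\frac\lambda{|y_k|}(\mathbb I-\hat y_k\otimes\hat y_k),\qquad G=\sum G_k,\qquad\beta=\sum\frac\lambda{|y_k|}.
\]
Then $\nabla\Psi(x)=A^{-1}$, where $A=\mathbb I+\nabla^2H(y)=\mathbb I+G-B$. The matrix $B$ comes from $q$. For small $c_0$ it satisfies $|B|\le1/2$ and $|\nabla B|\ls\lambda\varrho^{-2}\#I(y)$.

The matrix $G$ is nonnegative, has trace $2\beta$, and has eigenvalues at most $\beta$. Its two largest eigenvalues are therefore at least $\beta/2$. Thus the eigenvalues $m_1\ge m_2\ge m_3$ of $A^{-1}$ satisfy
\[
m_1\le2,\qquad m_2\le\frac2{1+\beta},\qquad\frac1{m_3}\le\frac32+\beta .
\]
Since $\Pi=A/\det A$, we get, in the operator norm,
\begin{equation}\label{cofb}
|\Pi|=m_1m_2\le\frac4{1+\beta},\qquad|\Pi|^2\det A=\frac{m_1m_2}{m_3}\ls1 .
\end{equation}
As $x$ approaches $\mathcal C$, we have $\beta\to\infty$. Hence $\Pi$ is continuous.

Differentiation with respect to $x_l$ is differentiation with respect to $y$ in the direction $h=A^{-1}\mathbf e_l$. With $S=A^{-1/2}(\pa_hA)A^{-1/2}$, we have
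\[
\pa_{x_l}\Pi=(\det A)^{-1}A^{1/2}\big(S-(\tr S)\mathbb I\big)A^{1/2},\qquad\mbox{so}\qquad|\pa_{x_l}\Pi|\le4|\Pi||S| .
\]
A direct computation gives
\[
\pa_hG_k=-\frac1{|y_k|}\big((\hat y_k\cdot h)G_k+G_kh\otimes\hat y_k+\hat y_k\otimes G_kh\big).
\]
Let $t_k=\tr(A^{-1}G_k)$. Then $|A^{-1/2}G_kA^{-1/2}|\le t_k$, and consequently $|A^{-1/2}G_kh|\le\sqrt2\,t_k$. It follows that
\[
|S|\ls\sum\frac{t_k}{|y_k|}+\frac{\lambda\,\#I(y)}{\varrho^2}.
\]
We have $\sum t_k\le3$ because $G\le A$, and also $t_k\le4\lambda/|y_k|$. By the Cauchy--Schwarz inequality,
\[
\Big(\sum\frac{t_k}{|y_k|}\Big)^2\ls\sum\frac{\min\{1,\lambda/|y_k|\}}{|y_k|^2}.
\]
Changing variables, and using \eqref{cofb} and $\lambda\#I(y)\le\varrho$, we conclude that
\[
\int_{\T^3\setminus\mathcal C}|\nabla\Pi|^2dx\ls n\int_{|y|<\varrho}\frac{\min\{1,\lambda/|y|\}}{|y|^2}\,dy+\frac\lambda{\varrho^3}\int\#I(y)\,dy\ls n\lambda\log\frac\varrho\lambda .
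\]
Finally, a continuous function that vanishes on $\mathcal C$ and belongs to $H^1(\T^3\setminus\mathcal C)$ belongs to $H^1(\T^3)$.
\end{proof}

From now on, $\lambda:=3r$. A loss of $\log N$ would give a power of $N$ after Gr\"onwall's lemma. We reduce the loss by collapsing in two stages.

\begin{proposition}\label{Pcap}
Let $Z_1,\dots,Z_n$ be distinct points such that every ball of radius $5R$ contains at most $c_0R/(2\lambda)$ of them. Set
\[
\mathcal P:=n\lambda+\lambda^2\sum_{\substack{j\ne k\\|Z_{jk}|\le8R}}\frac1{|Z_{jk}|}.
\]
For each coordinate vector $\mathbf e_c$, there is a divergence-free field $\zeta\in H^1(\T^3)$ with mean zero such that
\[
\zeta=\mathbf e_c\ \mbox{ on }\bigcup_kB(Z_k,\lambda),\qquad\|\zeta\|_\infty\ls1,\qquad\|\nabla\zeta\|_2^2\ls\Lambda\mathcal P,\qquad\|\zeta\|_{H^{-1}}\ls n\lambda R^{3/2}.
\]
\end{proposition}

\begin{proof}
Let $J=\lceil\Lambda\rceil$ and $\varrho_j=2^j\lambda/c_0$ for $1\le j\le J$. For large $N$, all these radii are less than $R$. Call $Z_k$ \emph{$j$-dense} if $\overline{B(Z_k,8\varrho_j)}$ contains more than $c_0\varrho_j/\lambda$ points. This ball then contains at least $c_0\varrho_j/(2\lambda)$ points other than $Z_k$. Hence
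\[
\sum_{j=1}^J\lambda\,\#\{j\mbox{-dense points}\}\ls\lambda^2\sum_{k\ne l}\ \sum_{j:\,8\varrho_j\ge|Z_{kl}|}\frac1{\varrho_j}\ls\mathcal P .
\]
Fix $j$ such that $\lambda\,\#\{j\mbox{-dense points}\}\ls\mathcal P/J$.

The points that are not $j$-dense form a $(\lambda,\varrho_j)$-sparse family. Let $\Psi_1$ be the associated map. It moves points by at most $R/2$, so the images under $\Psi_1$ of the $j$-dense points form a $(2\lambda,R)$-sparse family. Let $\Psi_2$ be the map associated with this second family. An empty family is assigned the identity. Since $\Psi_1$ is $2$-Lipschitz, $\Psi:=\Psi_2\circ\Psi_1$ is constant on every ball $B(Z_k,\lambda)$. Define
\[
\zeta:=\mathbf e_c-(\cof\nabla\Psi)^T\mathbf e_c=\mathbf e_c-\Pi_1\,(\Pi_2\circ\Psi_1)\,\mathbf e_c .
\]
This field is bounded and continuous, and it equals $\mathbf e_c$ on the balls. By Lemma \ref{Lcof},
\[
\int_{\T^3\setminus\mathcal C_1}|\Pi_1|^2|\nabla(\Pi_2\circ\Psi_1)|^2dx\ls\int_{\T^3\setminus\mathcal C_1}|(\nabla\Pi_2)\circ\Psi_1|^2\det\nabla\Psi_1\,dx=\|\nabla\Pi_2\|_2^2 .
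\]
Therefore $\zeta\in H^1$, and
\[
\|\nabla\zeta\|_2^2\ls\|\nabla\Pi_1\|_2^2+\|\nabla\Pi_2\|_2^2\ls n\lambda J+\frac{\mathcal P}J\log N\ls\Lambda\mathcal P .
\]
Write $\Psi(x)=x-\gamma(x)$ and take, for instance, $c=3$. In terms of components,
\[
\zeta=\mathbf e_3-\nabla\Psi^1\times\nabla\Psi^2=\curl\big(\gamma^1\mathbf e_2-\gamma^2\nabla\Psi^1\big).
\]
Thus $\zeta$ is divergence-free, has mean zero, and satisfies $\|\zeta\|_{H^{-1}}\ls\|\gamma\|_2$. By Lemma \ref{Lprox}(i), $|\gamma(x)|\ls\lambda\#\{k:|x-Z_k|\le3R\}$. The triangle inequality gives $\|\gamma\|_2\ls n\lambda R^{3/2}$.
\end{proof}

\section{Mean-field limit: from rigid spheres to EPNS}\label{sec:mf}

Fix a weak solution and a time $T_*\in(0,T)$ such that
\begin{equation}\label{boot}
\mf(t)\le\frac R{\log N}\qquad\mbox{for }0\le t\le T_* .
\end{equation}
This condition involves only the positions of the particles. The constants below do not depend on $T_*$. We shall often use
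\begin{equation}\label{num}
\Lambda\mf\le R\le\ell,\qquad N^2R^5=N^{-1}\le\mf .
\end{equation}

\subsection{Construction of the test function}

By \eqref{coer}, a ball of radius $5R$ contains at most $1+CN(R\mf)^{1/2}$ centers. For large $N$, this is at most $c_0R/(2\lambda)$. We may therefore apply Lemma \ref{Lprox} to $X(t)$, with $\varrho=R$. Let $Y_i(t)$ be the resulting points, and define
\[
U_i:=u(t,Y_i),\quad g_i:=g(t,Y_i),\quad\e_i:=r+|X_i-Y_i|,\quad\mk:=\frac1N\sum_i|V_i-U_i|^2,\quad\mv:=1+(N\mk)^{1/2}.
\]
We have $\lambda n_i\le R$, and \eqref{coer} gives $\frac\lambda N\sum_in_i\ls R\mf\le R^2$. Thus $\frac1N\sum_i\lambda^2n_i^2\ls R^3$. Lemma \ref{Lprox} now yields
\begin{equation}\label{Yest}
\e_i\ls R,\qquad\frac1N\sum_i\e_i^2\ls R^3,\qquad\frac1N\sum_i|\dot Y_i-U_i|^2\ls\mk+R^3,\qquad|V_i|+|\dot Y_i|\ls\mv .
\end{equation}
It also shows that the $U_i$ satisfy the hypotheses of Lemma \ref{Lcomm}. Set $r':=(1+N^{-1})r$.

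\begin{proposition}\label{Ptest}
There is a field $z=\curl\mathbf A\in L^\infty(0,T_*;H^1)\cap W^{1,\infty}(0,T_*;L^2)$ with the following properties.
\begin{enumerate}
\item[(i)] The field $\varphi:=v+z$ equals $U_i$ on $B(X_i,r')$.
\item[(ii)] $z=z^\sharp+z^\flat$, where
\[
\|z^\sharp\|_\infty+\|\nabla z^\sharp\|_2\ls\kappa,\qquad\|z^\sharp\|_2^2\ls\kappa^2N^{-4/3},\qquad\|z^\flat\|_{H^1}^2\ls\kappa^2\Lambda\mf .
\]
\item[(iii)] $\|\pa_t\mathbf A\|_2^2\ls\kappa^2\mv^2/N\ls\kappa^2(\mk+N^{-1})$.
\item[(iv)] If $w\in\mathsf V$ is rigid on each $B_i$ and $W_i:=w(X_i)$, then
\[
\Big|\int\nabla z:\nabla w\,dx-\frac1N\sum_ig_i\cdot W_i+\int\rho g\cdot w\,dx\Big|\ls\kappa(\Lambda\mf)^{1/2}\|w\|_{H^1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,2]$ and is supported in $[0,3)$.

\medskip
\noindent$\bullet$ (Step A: Isolated and crowded particles) Introduce the clock and the partition of unity
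\[
\tau(t):=\frac1r\int_0^t\big(1+\max_i|V_i|\big)ds,\qquad h_n(t):=(1-|\tau(t)-n|)_+,\qquad 0\le n\le\lceil\tau(T_*)\rceil .
\]
Define $t_n$ by $\tau(t_n)=\min\{n,\tau(T_*)\}$. At almost every time, at most two of the $h_n$ or their derivatives are nonzero, and $|\dot h_n|\ls\mv/r$. If $h_n(t)>0$, then
\begin{equation}\label{window}
|X_i(t)-X_i(t_n)|\le r\quad\mbox{for all }i,\qquad\mbox{and hence}\qquad|X_{ij}(t)|\le2|X_{ij}(t_n)| .
\end{equation}
Set
\[
\mb_n:=\{i:d_i(t_n)<30r\},\qquad\theta_i(t):=\sum_{n:\,i\notin\mb_n}h_n(t)\in[0,1].
\]
By \eqref{window},
\begin{equation}\label{theta}
\theta_i>0\ \Longrightarrow\ d_i\ge28r\mbox{ and }s_i\ge7r,\qquad\qquad\theta_i<1\ \Longrightarrow\ d_i\le32r\mbox{ and }s_i\le8r .
\end{equation}

\medskip
\noindent$\bullet$ (Step B: Correctors for isolated particles) We use the classical truncated Stokes flow, as in \cite{Al,DGR}. Define the $C^{1,1}$ function
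\[
\psi(s):=1\quad\mbox{for }s\le r',\qquad\psi(s):=\frac{3r'}{2s}-\frac{r'^3}{2s^3}\quad\mbox{for }s\ge r' .
\]
Whenever $\theta_i>0$, let
\[
A_i:=\frac12\chi\Big(\frac{3|x-X_i|}{s_i}\Big)\psi(|x-X_i|)\,g_i\times(x-X_i),\qquad z_i:=\curl A_i,\qquad z^\sharp:=\sum_i\theta_iz_i .
\]
The field $z_i$ equals $g_i$ on $B(X_i,r')$ and is supported in $B_i^*$. By \eqref{theta}, it vanishes on $B(X_j,2r)$ for $j\ne i$. With $\langle x\rangle_i:=\max\{r,|x-X_i|\}$, we have on $B_i^*$
\[
|A_i|\ls\kappa r,\qquad|z_i|\ls\frac{\kappa r}{\langle x\rangle_i},\qquad|\nabla z_i|\ls\frac{\kappa r}{\langle x\rangle_i^2},\qquad|\pa_t(\theta_iA_i)|\ls\frac{\kappa\mv r}{\langle x\rangle_i}.
\]
For the last bound, we used $|\dot s_i|\ls\mv$, $|\dot g_i|\ls\kappa\mv$ and $|\dot\theta_i|\ls\mv/r$, together with the fact that $\dot\theta_i=0$ a.e. on $\{s_i>8r\}$. The supports are disjoint and $s_i\le\ell$. This proves the bounds on $z^\sharp$ in (ii), and
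\begin{equation}\label{dt1}
\Big\|\pa_t\sum_i\theta_iA_i\Big\|_2^2\ls\kappa^2\mv^2Nr^2\ell\ls\kappa^2\mv^2/N .
\end{equation}

\medskip
\noindent$\bullet$ (Step C: Correctors for crowded particles) Fix $n$ and $c$. Let $\zeta$ be the field given by Proposition \ref{Pcap} for the points $X_i(t_n)$, $i\in\mb_n$. Let $t$ be any time with $h_n(t)>0$. By \eqref{window} and \eqref{coer}, we have $\#\mb_n\ls N\mf(t)$ and $\mathcal P\ls\mf(t)$. Consequently,
\begin{equation}\label{zeta}
\|\nabla\zeta\|_2^2\ls\Lambda\mf(t),\qquad\|\zeta\|_{H^{-1}}\ls R^{5/2}.
\end{equation}

We now remove $\zeta$ near the other particles. For $i\notin\mb_n$, let $O_i=B(X_i(t_n),4r)$; this ball is contained in $B_i^*(t)$. A cut-off and Bogovskii's operator on an annulus \cite[Section III.3]{Ga} give a divergence-free $\zeta_i\in H_0^1(O_i)$ that equals $\zeta$ on $B(X_i(t_n),3r)$ and satisfies
\[
\|\nabla\zeta_i\|_2^2\ls\|\nabla\zeta\|_{L^2(O_i)}^2+r^{-2}\|\zeta\|_{L^2(O_i)}^2\ls\|\nabla\zeta\|_{L^2(B_i^*)}^2+\frac r{|B_i^*|}\int_{B_i^*}|\zeta|^2dx .
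\]
The second inequality follows from H\"older's inequality and the scale-invariant estimate $\|\zeta-\bar\zeta\|_{L^6(B_i^*)}\ls\|\nabla\zeta\|_{L^2(B_i^*)}$, where $\bar\zeta$ is the average over $B_i^*$. Summing, and applying \eqref{dual} to $|\zeta|^2$, we obtain
\[
\sum_i\|\nabla\zeta_i\|_2^2\ls\|\nabla\zeta\|_2^2+\int|\zeta|^2\mu^*dx\ls\|\zeta\|_{H^1}^2+\mf^{1/2}\|\zeta\|_\infty\|\nabla\zeta\|_2\ls\Lambda\mf(t).
\]
The $\zeta_i$ have mean zero and disjoint supports. By Poincar\'e's inequality, $\|\sum_i\zeta_i\|_{H^{-1}}\ls r^2R^{1/2}\le R^{5/2}$. Hence $\zeta-\sum_i\zeta_i$ also satisfies \eqref{zeta}. On $B(X_i(t_n),3r)$, this field equals $\mathbf e_c$ if $i\in\mb_n$ and vanishes if $i\notin\mb_n$. Set
\[
\ma^{n,c}:=\curl(-\Delta)^{-1}\Big(\zeta-\sum_i\zeta_i\Big),\qquad\ma^c(t):=\sum_nh_n(t)\ma^{n,c}.
\]
By \eqref{window},
\begin{equation}\label{Aval}
\curl\ma^c=(1-\theta_i)\mathbf e_c\quad\mbox{on }B(X_i,2r).
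\end{equation}
Furthermore, using \eqref{num},
\begin{equation}\label{Aest}
\|\ma^c\|_2\ls R^{5/2},\qquad\|\nabla^2\ma^c\|_2^2\ls\Lambda\mf\le R,\qquad\|\pa_t\ma^c\|_2^2\ls\mv^2r^{-2}R^5\ls\mv^2/N .
\end{equation}
Interpolation, including the inequality $\|\ma\|_\infty\ls\|\ma\|_2^{1/4}\|\ma\|_{H^2}^{3/4}$, gives
\begin{equation}\label{Aint}
\|\nabla\ma^c\|_2\ls R^{3/2},\qquad\|\ma^c\|_\infty\ls R .
\end{equation}

\medskip
\noindent$\bullet$ (Step D: Freezing $v$ and $g$ near the particles) Let
\[
\eta:=1-\prod_i\big(1-\chi(|x-X_i|/r)\big).
\]
This function equals $1$ on $\bigcup_iB(X_i,2r)$ and is supported in $\bigcup_iB(X_i,3r)$. These balls have bounded overlap, so $|\nabla^j\eta|\ls r^{-j}$ and $|\pa_t\eta|\ls\mv/r$. On $B(X_i,3r)$, define
\[
Q(x):=\int_0^1\vartheta\,\big(v(Y_i+\vartheta(x-Y_i))-v(Y_i)\big)\times(x-Y_i)\,d\vartheta,\qquad\tilde g(x):=g_i-g(x).
\]
The definitions agree on overlaps, because $|X_{ij}|\le6r=2\lambda$ implies $Y_i=Y_j$. Since $\nabla\cdot v=0$, we have $\curl Q=v-v(Y_i)$. On $B(X_i,3r)$, for $j=0,1,2$,
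\[
|\nabla^j(\eta Q)|\ls\kappa\e_i^2r^{-j},\quad|\pa_t(\eta Q)|\ls\kappa\mv\e_i^2/r,\quad|\nabla^j(\eta\tilde g)|\ls\kappa\e_ir^{-j},\quad|\pa_t(\eta\tilde g)|\ls\kappa\mv\e_i/r .
\]
By \eqref{Yest} and \eqref{num}, $r^{-1}\sum_i\e_i^4\ls N^2R^5=1/N$. Therefore
\begin{equation}\label{Qest}
\|\eta Q\|_{H^2}^2\ls\kappa^2/N,\qquad\|\pa_t(\eta Q)\|_2^2\ls\kappa^2\mv^2/N .
\end{equation}
The field $\Gamma:=g+\eta\tilde g$ equals $g_i$ on $B(X_i,2r)$. In the same way, it satisfies
\[
\|\Gamma\|_\infty\ls\kappa,\qquad\|\nabla\Gamma\|_\infty\ls\kappa NR,\qquad\|\nabla^2\Gamma\|_2\ls\kappa NR^{3/2},\qquad\|\pa_t\Gamma\|_2\ls\kappa\mv .
\]
Combining these bounds with \eqref{Aest}, \eqref{Aint} and \eqref{num}, we get, for each component $\Gamma_c$,
\begin{equation}\label{GA}
\begin{aligned}
\|\nabla^2(\Gamma_c\ma^c)\|_2&\ls\kappa\big((\Lambda\mf)^{1/2}+NR^{5/2}\big)\ls\kappa(\Lambda\mf)^{1/2},\\
\|\pa_t(\Gamma_c\ma^c)\|_2&\ls\kappa\mv\big(R+N^{-1/2}\big)\ls\kappa\mv N^{-1/2}.
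\end{aligned}
\end{equation}

\medskip
\noindent$\bullet$ (Step E: Proof of (i)--(iii)) Define
\[
\mathbf A:=\sum_i\theta_iA_i+\sum_{c=1}^3\Gamma_c\ma^c-\eta Q,\qquad z:=\curl\mathbf A,\qquad z^\flat:=z-z^\sharp .
\]
The stated regularity of $z$ follows from the formulas, since $X_i$, $Y_i$, $s_i$ and $h_n$ are Lipschitz and there are finitely many fields $\ma^{n,c}\in H^2$. On $B(X_i,r')$, \eqref{Aval} gives
\[
v+z=v+\theta_ig_i+(1-\theta_i)g_i-(v-v(Y_i))=u(Y_i),
\]
which is (i). The field $z^\flat$ has mean zero, so \eqref{Qest} and \eqref{GA} complete the proof of (ii). Property (iii) follows from \eqref{dt1}, \eqref{Qest} and \eqref{GA}.

\medskip
\noindent$\bullet$ (Step F: The drag force) Suppose that $\theta_i>0$, and put the origin at $X_i$. The field $\curl(\frac12\psi\,g_i\times x)$ is the Stokes flow generated by a sphere of radius $r'$ with velocity $g_i$. Its pressure is $\frac32r'g_i\cdot x/|x|^3$ outside the sphere, and we extend it by zero inside. The jump of the traction on the sphere is the constant $3g_i/(2r')$. Multiplying the pressure by $\chi(3|x|/s_i)$, we obtain
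\[
-\Delta z_i+\nabla p_i=6\pi r'g_i\,\sigma_i-F_i,\qquad|F_i|\ls\kappa rs_i^{-3}\mathbf 1_{B_i^*},
\]
where $\sigma_i$ is the uniform probability measure on $\pa B(X_i,r')$. Integration gives $\int F_i\,dx=6\pi r'g_i$. Let $\bar w_i$ be the average of $w$ over $B_i^*$. Testing against $w$ and using Poincar\'e's inequality,
\[
\int\nabla z_i:\nabla w\,dx=6\pi r'g_i\cdot\Big(\int w\,d\sigma_i-\bar w_i\Big)+O\big(\kappa rs_i^{-1/2}\|\nabla w\|_{L^2(B_i^*)}\big).
\]
By the Cauchy--Schwarz inequality along rays, the averages of $w$ over concentric spheres of radii $b_1<b_2$ differ by at most $(b_1^{-1}-b_2^{-1})^{1/2}$ times the $L^2$ norm of $\nabla w$ on the larger ball. The average equals $W_i$ for radii up to $r$. Hence
\begin{equation}\label{avg}
\Big|\int w\,d\sigma_i-W_i\Big|\ls\|\nabla w\|_{L^2(B_i^*)},\qquad|\bar w_i-W_i|\ls r^{-1/2}\|\nabla w\|_{L^2(B_i^*)} .
\end{equation}
The second estimate holds for every $i$. Since $6\pi r'=N^{-1}+N^{-2}$, we find
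\[
\int\nabla z_i:\nabla w\,dx=\frac1Ng_i\cdot(W_i-\bar w_i)+O\big(\kappa rs_i^{-1/2}\|\nabla w\|_{L^2(B_i^*)}\big).
\]
If $\theta_i<1$, then $s_i\le8r$, and by \eqref{avg} the term $\frac1Ng_i\cdot(W_i-\bar w_i)$ is no larger than the error term. We may therefore multiply by $\theta_i$ and sum over all $i$. Since $\sum_ir^2/s_i\ls\mf$, we obtain
\[
\int\nabla z^\sharp:\nabla w\,dx=\frac1N\sum_ig_i\cdot(W_i-\bar w_i)+O\big(\kappa\mf^{1/2}\|\nabla w\|_2\big).
\]
Finally, $|g_i-g|\ls\kappa\ell$ on $B_i^*$. Applying \eqref{dual} to $g\cdot w$ and to $|w|$ gives
\[
\Big|\frac1N\sum_ig_i\cdot\bar w_i-\int\rho g\cdot w\,dx\Big|\ls\Big|\int g\cdot w\,(\mu^*-\rho)\,dx\Big|+\kappa\ell\int|w|\mu^*dx\ls\kappa\mf^{1/2}\|w\|_{H^1}.
\]
Together with the bound on $z^\flat$, this proves (iv).
\end{proof}

\subsection{Modulated energy estimate}

Let $w:=v^N-\varphi$ and $W_i:=V_i-U_i$, and define
\[
\mr:=\frac12\int(1+\rho^N)|w|^2dx=\frac12\|w\|_2^2+\frac12\mk+\frac{r^2}{5N}\sum_i|\omega_i|^2 .
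\]

\begin{proposition}\label{Pgron}
For a.e. $t\in(0,T_*)$,
\[
(\mr+\mf)(t)+\frac12\int_0^t\|\nabla w\|_2^2\,ds\le(\mr+\mf)(0)+C\int_0^t\kappa\,(\mr+\Lambda\mf)\,ds .
\]
\end{proposition}

\begin{proof}
We first check that $\varphi$ may be used in Definition \ref{Dweak}(iii). Extend it by its endpoint values outside $[0,T_*]$ and mollify in $(t,x)$. Since $r'>r$ and the $X_i$ are Lipschitz, sufficiently fine mollifications have zero gradient near the solids. They converge in $C_tL^2\cap H^1_tL^2\cap L^4_tH^1$, and uniformly on the solids. As $v^N\in L^{8/3}_tL^4$, every term passes to the limit.

Subtract the momentum identity from the energy inequality, and add the increment of $\frac12\|\varphi\|_2^2+\frac1{2N}\sum_i|U_i|^2$. Using $\int(v^N\cdot\nabla)\varphi\cdot\varphi\,dx=0$, we obtain
\[
[\mr]_0^t+\int_0^t\|\nabla w\|_2^2\,ds\le\int_0^t\Big(-\int\big((\pa_t\varphi+(v^N\cdot\nabla)\varphi)\cdot w+\nabla\varphi:\nabla w\big)dx+\frac1N\sum_iW_i\cdot(E_i-\dot U_i)\Big)ds .
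\]
The equations for $v$ and $u$ give
\begin{align*}
&\int\big((\pa_tv+(v\cdot\nabla)v)\cdot w+\nabla v:\nabla w\big)dx=\int\rho g\cdot w\,dx,\\
&\dot U_i=E(Y_i)-g_i+\big((\dot Y_i-U_i)\cdot\nabla\big)u(Y_i).
\end{align*}
Since $v^N=v+z+w$, it follows that
\[
[\mr+\mf]_0^t+\int_0^t\|\nabla w\|_2^2\,ds\le\int_0^t\sum_{k=1}^5\mathcal I_k\,ds,
\]
where
\begin{align*}
\mathcal I_1&:=\frac1N\sum_ig_i\cdot W_i-\int\rho g\cdot w\,dx-\int\nabla z:\nabla w\,dx,\\
\mathcal I_2&:=-\int\pa_t\mathbf A\cdot\curl w\,dx,\\
\mathcal I_3&:=\int(v^N\cdot\nabla)w\cdot z\,dx-\int((z+w)\cdot\nabla)v\cdot w\,dx,\\
\mathcal I_4&:=\frac{d\mf}{dt}+\frac1N\sum_ie_i\cdot W_i,\\
\mathcal I_5&:=\frac1N\sum_iW_i\cdot\Big(E(X_i)-E(Y_i)-\big((\dot Y_i-U_i)\cdot\nabla\big)u(Y_i)\Big).
\end{align*}

\noindent$\diamond$ (Estimates for $\mathcal I_1$ and $\mathcal I_2$) By Proposition \ref{Ptest}(iii)--(iv) and Young's inequality,
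\[
\mathcal I_1+\mathcal I_2\le\tfrac14\|\nabla w\|_2^2+C\kappa(\mr+\Lambda\mf).
\]

\noindent$\diamond$ (Estimate for $\mathcal I_3$) Proposition \ref{Ptest}(ii) implies
\[
\|z\|_2+\|z\|_4^2\ls\kappa(\Lambda\mf)^{1/2},\qquad\|z\|_3\ls\kappa N^{-1/4}.
\]
By Sobolev's inequality, for large $N$,
\begin{align*}
\mathcal I_3&\le\|\nabla w\|_2\big(\|v\|_\infty\|z\|_2+\|z\|_4^2+\|z\|_3\|w\|_6\big)+C\kappa\big(\|z\|_2^2+\|w\|_2^2\big)\\
&\le\tfrac14\|\nabla w\|_2^2+C\kappa(\mr+\Lambda\mf).
\end{align*}

\noindent$\diamond$ (Estimates for $\mathcal I_4$ and $\mathcal I_5$) Lemma \ref{Lcomm} gives $\mathcal I_4\ls\kappa\mf$. Since $\|\nabla E\|_\infty\ls\kappa$, \eqref{Yest} gives $\mathcal I_5\ls\kappa(\mk+R^3)\ls\kappa(\mr+\mf)$.

Adding these estimates completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Under \eqref{boot}, we have $\|z\|_2^2\ls\Lambda\mf$ and $\frac1N\sum_i|U_i-u(X_i)|^2\ls R^3$. Also $|\mw_N|\ls\mf$. Hence
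\[
\mh_N\ls\Lambda(\mr+\mf),\qquad\mr+\mf\ls\Lambda(\mh_N+\ell^2).
\]
Proposition \ref{Pgron} and Gr\"onwall's lemma now give, for a.e. $t\le T_*$,
\begin{equation}\label{final}
\mh_N(t)+\mf(t)+\int_0^t\|\nabla w\|_2^2\,ds\le e^{C\Lambda}\big(\mh_N(0)+\ell^2\big),
\end{equation}
where $C$ depends only on $M$ and $L$.

By {\bf(H)}, and since $\min\{\alpha,2/3\}>3/5$, both $\mf(0)$ and the right-hand side of \eqref{final} are at most $R/(2\log N)$ for $N\ge N_0$. The function $\mf$ is continuous, so there can be no first time at which it reaches $R/\log N$. Thus \eqref{boot} and \eqref{final} hold for every $T_*<T$.

Let $\Phi$ be $1$-Lipschitz on $\T^3\times\R^3$. Applying \eqref{dual} to $x\mapsto\Phi(x,u(x))$, we find
\[
\Big|\frac1N\sum_i\Phi(X_i,V_i)-\int\Phi(x,u(x))\rho\,dx\Big|\ls\mh_N^{1/2}+\ell+\mf^{1/2}.
\]
Together with \eqref{final}, this proves \eqref{main}.

It remains to prove \eqref{diss}. The field $\varphi$ is bounded in $H^1$, so Proposition \ref{Ptest}(iv) can be applied with $\varphi$ in place of $w$. Uniformly in time, as $N\to\infty$,
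\begin{align*}
\|\nabla\varphi\|_2^2&=\|\nabla v\|_2^2-\int\Delta v\cdot z\,dx+\frac1N\sum_ig_i\cdot U_i-\int\rho g\cdot\varphi\,dx+o(1)\\
&=\|\nabla v\|_2^2+\int\rho g\cdot(u-v)\,dx+o(1).
\end{align*}
Here we used $\|z\|_2\to0$, \eqref{Yest} and \eqref{dual}. Since $\nabla w\to0$ in $L^2_tL^2$ by \eqref{final}, this proves \eqref{diss}. \qed

\section{Random data and convergence for all time}\label{sec:glob}

\subsection{Proof of Corollary \ref{C1}}

Write $(\rho_0,u_0,v_0)$ for the initial data of \eqref{macro}. The probability that two centers are within distance $8r$ is at most $CN^2r^3\le C/N$. Outside this event, one admissible choice is
\[
v^N(0)=v_0+\sum_i\curl\Big(\chi\Big(\frac{|x-X_i|}r\Big)\int_0^1\vartheta\,\big(u_0(X_i)-v_0(X_i+\vartheta(x-X_i))\big)\times(x-X_i)\,d\vartheta\Big).
\]
This field equals $u_0(X_i)$ on $B_i$, and $\|v^N(0)-v_0\|_2^2\ls Nr^3$. By independence,
\[
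\mathbb E\,\mw_N(0)=-\frac1{2N}\iint K(x-y)\rho_0(x)\rho_0(y)\,dxdy\le0 .
\]
Thus $\mathbb E\,\mf(0)\le C_0N^{-2/3}$. Since $\mf>0$, Markov's inequality shows that $\mh_N(0)\ls N^{-2/3+\delta}$ with probability at least $1-CN^{-\delta}$. As $\delta<1/15$, assumption {\bf(H)} then holds for large $N$. The conclusion follows from \eqref{main}; the remaining values of $N$ are covered by enlarging $C$. \qed

\subsection{Proof of Theorem \ref{T2}}

We use \cite[Theorem 1.3 and Corollary 3.2]{CJ} with $d=3$ and $s=5$. These results state that, for sufficiently small data, \eqref{macro} has a global solution in $C([0,\infty);H^5\times H^6\times H^6)$, and that
\begin{equation}\label{CJb}
\sup_{t\ge0}\big(\|\rho-1\|_{H^5}+\|u\|_{H^6}+\|v\|_{H^6}\big)\le C\big(\|\rho_0-1\|_{H^5}+\|u_0\|_{H^6}+\|v_0\|_{H^6}\big).
\end{equation}
By the equations and Sobolev's embedding, the solution has the smoothness required in Definition \ref{Dreg}, and $M<\infty$. We may also assume that $\frac12\le\rho\le\frac32$. It remains to prove that $L<\infty$.

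The vector $u_\infty:=\frac12\int(\rho u+v)\,dx$ is conserved. After a Galilean transformation, we may suppose for the moment that it vanishes. The energy identity reads
\[
\frac{d}{dt}\mathcal E=-\mathcal D,\qquad\mathcal E:=\frac12\int(\rho|u|^2+|v|^2+|E|^2)\,dx,\qquad\mathcal D:=\int(|\nabla v|^2+\rho|g|^2)\,dx .
\]
The mean $\bar v$ of $v$ satisfies $2\bar v=-\int\rho g\,dx-\int\rho(v-\bar v)\,dx$. By Poincar\'e's inequality, $\|u\|_2^2+\|v\|_2^2\ls\mathcal D$. The field $-\pa_tE$ is the gradient part of $\rho u$, and $\nabla E$ is bounded. Therefore
\[
\frac d{dt}\int\rho u\cdot E\,dx=\int\big(\rho|E|^2-\rho g\cdot E+\rho u\otimes u:\nabla E+\rho u\cdot\pa_tE\big)dx\ge\frac14\|E\|_2^2-C\mathcal D .
\]
For a small constant $c>0$, the functional $\mathcal E-c\int\rho u\cdot E\,dx$ is comparable to $\mathcal E$ and decays exponentially.

Return to the original frame and interpolate with \eqref{CJb}. We find that $\|\rho-1\|_{H^4}$, $\|u-u_\infty\|_{H^5}$ and $\|v-u_\infty\|_{H^5}$ decay exponentially. By the equations, so do $\|\pa_tu\|_{H^3}$ and $\|\pa_tv\|_{H^3}$. Hence $\kappa$ decays exponentially, and $L<\infty$. \qed

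\appendix

\section{Global weak solutions of the particle system}\label{app}

The existence theory of \cite{Fe,SST} is stated for bounded domains and given forces. For completeness, we give a proof in our setting. It uses the viscosity penalization of \cite{SST}. Throughout this appendix, $N$ is fixed.

\begin{theorem}
For all initial data, \eqref{micro} has a weak solution on $[0,\infty)$ in the sense of Definition \ref{Dweak}.
\end{theorem}

\begin{proof}
\noindent$\bullet$ (Step A: Approximation) For a field $w$, set
\[
V[X,w]:=\int w(X+y)\,\delta^r(y)\,dy,\qquad\Omega[X,w]:=\frac5{2r^2}\int y\times w(X+y)\,\delta^r(y)\,dy .
\]
Then $V+\Omega\times(x-X)$ is the $L^2(B(X,r))$ projection of $w$ onto rigid fields. Modify $K$ on $B(0,r)$ so that it becomes smooth and stays even. Let $P_n$ be the projection onto divergence-free trigonometric polynomials of degree at most $n$.

We seek $v^n$ in the range of $P_n$, with $v^n(0)=P_nv^N(0)$, and centers $X_i^n$ with the given initial values. We require $\dot X_i^n=V_i^n:=V[X_i^n,v^n]$. With $\omega_i^n:=\Omega[X_i^n,v^n]$, we also require that, for all $\phi$ in the range of $P_n$,
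\begin{equation}\label{gal}
\begin{aligned}
&\int\big((\pa_tv^n+(v^n\cdot\nabla)v^n)\cdot\phi+\nabla v^n:\nabla\phi\big)dx+n\sum_i\int_{B(X_i^n,r)}Dv^n:D\phi\,dx\\
&\qquad+\frac1N\sum_i\Big((\dot V_i^n-E_i^n)\cdot V[X_i^n,\phi]+\frac25r^2\dot\omega_i^n\cdot\Omega[X_i^n,\phi]\Big)=0 .
\end{aligned}
\end{equation}
The coefficient of $\pa_tv^n$ is positive definite, so this is a smooth system of ordinary differential equations. Taking $\phi=v^n$ gives
\[
\frac12\frac d{dt}\Big(\|v^n\|_2^2+\frac1N\sum_i\big(|V_i^n|^2+\tfrac25r^2|\omega_i^n|^2\big)\Big)+\|\nabla v^n\|_2^2+n\sum_i\|Dv^n\|_{L^2(B(X_i^n,r))}^2=\frac1N\sum_iE_i^n\cdot V_i^n .
\]
The solutions are therefore global. Along a subsequence, on every bounded time interval, $X^n\to X$ uniformly, and $v^n\to v^N$ weakly in $L^2_t\mathsf V$ and weakly-$*$ in $L^\infty_t\mathsf H$.

The limit is rigid on each $B_i$, and $\dot X_i=V[X_i,v^N]$. If two open balls overlap, their rigid motions coincide, and the distance between their centers has zero derivative. Hence $|X_{ij}|\ge2r$ at all times, and the modification of $K$ has no effect on the limit.

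\medskip
\noindent$\bullet$ (Step B: Strong convergence) Fix a time $t_0$ and $\delta>0$. Let $(\psi_j)$ be a dense sequence of smooth fields compactly supported in $\T^3\setminus\bigcup_i\overline{B_i(t_0)}$. We claim that there is $k$ such that every $w\in\mathsf V$, with mean $\bar w$, satisfies
\begin{equation}\label{ehr}
\|w-\bar w\|_2\le\delta\|\nabla w\|_2+k\sum_i\|Dw\|_{L^2(B(X_i(t_0),r-1/k))}+k\sum_{j\le k}\Big|\int w\cdot\curl\psi_j\,dx\Big| .
\end{equation}
Otherwise, Rellich's theorem produces a nonzero $w\in\mathsf V$ with mean zero that is rigid in the balls and curl-free outside them. Then $\curl w=\sum_ic_i\mathbf 1_{B_i}$ with constant vectors $c_i$. This field is divergence-free only if all the $c_i$ vanish. Thus $w=0$, a contradiction.

Apply \eqref{ehr} to $w^n=v^n-v^N$ on a small time interval around $t_0$. On this interval, for large $n$, the smaller balls lie inside the particles and the supports of $\psi_1,\dots,\psi_k$ lie outside them. By the penalization bound, the second term on the right of \eqref{ehr} tends to zero in $L^2_t$.

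For the third term, use \eqref{gal} with $\phi=P_n\curl\psi_j$. These fields converge to $\curl\psi_j$ in $C^2$ faster than any power of $n$. After integration in time, the penalization and particle terms therefore tend to zero. It follows that $\int v^n\cdot\curl\psi_j\,dx$ is uniformly Lipschitz in time, up to an error that tends to zero uniformly. So the third term also tends to zero in $L^2_t$.

A finite covering in time, followed by $\delta\to0$, gives $w^n-\overline{w^n}\to0$ in $L^2_tL^2$. Since $\sum_iE_i^n=0$, the momentum $\int v^ndx+\frac1N\sum_iV_i^n$ is conserved. Comparing it with its limit shows that $2\overline{w^n}\to0$ in $L^2_t$. Hence $v^n\to v^N$ in $L^2_tL^2$ and, along a subsequence, in $L^2$ for a.e. $t$.

\medskip
\noindent$\bullet$ (Step C: Passage to the limit) Let $\varphi$ be as in Definition \ref{Dweak}(iii). Take $\phi=P_n\varphi(t)$ in \eqref{gal}, and integrate by parts in time. For large $n$, $\varphi$ is rigid on each $B(X_i^n,r)$. The penalization term is therefore $O(\sqrt n\,\|\nabla(P_n\varphi-\varphi)\|_\infty)$, and it tends to zero.

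The motion of the centers produces terms containing $(V_i^n\cdot\nabla)\varphi$. On $B(X_i^n,r)$, this is a constant vector orthogonal to $V_i^n$, so these terms vanish in the limit. The remaining terms converge by Steps A and B. Since $v^N$ is rigid on the balls, we obtain (iii). Inequality (iv) follows from the energy identity by lower semicontinuity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} G. Allaire, Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes I, Arch. Rational Mech. Anal., 113, (1991), 209--259.

\bibitem{AKS} O. Anoshchenko, E. Khruslov, and H. Stephan, Global weak solutions to the Navier--Stokes--Vlasov--Poisson system, J. Math. Phys. Anal. Geom., 6, (2010), 143--182.

\bibitem{BDGR} E. Bernard, L. Desvillettes, F. Golse, and V. Ricci, A derivation of the Vlasov--Navier--Stokes model for aerosol flows from kinetic theory, Commun. Math. Sci., 15, (2017), 1703--1741.

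\bibitem{BFRZ1} M. Bravin, E. Feireisl, A. Roy, and A. Zarnescu, On the collective effect of a large system of heavy particles immersed in a Newtonian fluid, arXiv:2407.08595.

\bibitem{BFRZ2} M. Bravin, E. Feireisl, A. Roy, and A. Zarnescu, On the impact of clusters of rigid balls on the motion of a viscous fluid, arXiv:2607.16470.

\bibitem{Br} H. C. Brinkman, A calculation of the viscous force exerted by a flowing fluid on a dense swarm of particles, Appl. Sci. Res., 1, (1949), 27--34.

\bibitem{CC} J. A. Carrillo and Y.-P. Choi, Mean-field limits: from particle descriptions to macroscopic equations, Arch. Ration. Mech. Anal., 241, (2021), 1529--1573.

\bibitem{CJ} Y.-P. Choi and J. Jung, On the dynamics of charged particles in an incompressible flow: from kinetic-fluid to fluid-fluid models, arXiv preprint, August 2020. The numbering of statements refers to this version.

\bibitem{DGR} L. Desvillettes, F. Golse, and V. Ricci, The mean-field limit for solid particles in a Navier--Stokes flow, J. Stat. Phys., 131, (2008), 941--967.

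\bibitem{Fe} E. Feireisl, On the motion of rigid bodies in a viscous incompressible fluid, J. Evol. Equ., 3, (2003), 419--441.

\bibitem{FRZ} E. Feireisl, A. Roy, and A. Zarnescu, On the motion of a large number of small rigid bodies in a viscous incompressible fluid, J. Math. Pures Appl., 175, (2023); arXiv:2209.09284.

\bibitem{FLR} F. Flandoli, M. Leocata, and C. Ricci, The Navier--Stokes--Vlasov--Fokker--Planck system as a scaling limit of particles in a fluid, J. Math. Fluid Mech., 23, (2021).

\bibitem{Ga} G. P. Galdi, An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems, 2nd ed., Springer, 2011.

\bibitem{GH} A. Giunti and R. M. H\"ofer, Homogenization for the Stokes equations in randomly perforated domains under almost minimal assumptions on the size of the holes, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 36, (2019); arXiv:1809.04491.

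\bibitem{GOPR} L. Gouden\`ege, C. Olivera, G. Planas, and A. Richard, Quantitative approximation of the Vlasov(--Fokker--Planck)--Navier--Stokes system by stochastic particle systems, arXiv:2604.18871.

\bibitem{Hi} M. Hillairet, On the homogenization of the Stokes problem in a perforated domain, Arch. Ration. Mech. Anal., 230, (2018); arXiv:1604.04379.

\bibitem{HJBV} T. D. Hocking, A. Joulin, F. Bach, and J.-P. Vert, Clusterpath: an algorithm for clustering using convex fusion penalties, Proceedings of the 28th International Conference on Machine Learning, 2011.

\bibitem{HMS} R. M. H\"ofer, A. Mecherbet, and R. Schubert, Derivation of the monokinetic Vlasov--Stokes equations, arXiv:2511.14612.

\bibitem{HS} R. M. H\"ofer and R. Schubert, Sedimentation of particles with very small inertia II: Derivation, Cauchy problem and hydrodynamic limit of the Vlasov--Stokes equation, arXiv:2311.01891.

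\bibitem{SST} J. A. San Mart\'in, V. Starovoitov, and M. Tucsnak, Global weak solutions for the two-dimensional motion of several rigid bodies in an incompressible viscous fluid, Arch. Ration. Mech. Anal., 161, (2002), 113--147.

\bibitem{Se} S. Serfaty, Mean field limit for Coulomb-type flows, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J., 169, (2020), 2887--2935.

\end{thebibliography}

\end{document}
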